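\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\dcl{\mathrm{dcl}}
\def\acl{\mathrm{acl}}
\def\tp{\mathrm{tp}}
\def\Th{\mathrm{Th}}
\def\M{\mathfrak M}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\S{\mathcal S}
\def\res{{\restriction}}
\def\bew{\par\noindent{\em Proof: }}
\def\bewbeh{\par\noindent{\em Proof of Claim: }}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Arithmetical models, level by level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{uncountably categorical; computable model; arithmetical; internal; analysable; level; binding group; finite Morley rank}
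\subjclass[2020]{03C57, 03C45, 03C35}
\begin{abstract}If an uncountably categorical theory has a computable model, then all its countable models have arithmetical copies. Andrews and Knight proved this for strongly minimal theories; we obtain it from a preservation theorem for analysability, which also applies to groups of finite Morley rank. In contrast to the strongly minimal case, no finite number of jumps suffices for all theories.\end{abstract}
\maketitle

\section{Introduction}
Recall that a structure whose universe is a set of natural numbers is {\em computable} if its atomic diagram is, and {\em arithmetical} if its atomic diagram is computable in a finite iterate $0^{(n)}$ of the Turing jump. The countable models of an uncountably categorical theory are classified by a single dimension \cite{bl}, so one expects them to be of similar complexity. If the theory is decidable, they all have decidable copies, by a theorem of Harrington \cite{ha} and Khisamiev \cite{kh}. However, Goncharov \cite{go} showed that one model may be computable while the others have no computable copies. This leads to the problem of how complicated the other models can be, and in particular whether they must be arithmetical. The Harrington--Khisamiev theorem bounds them by $0^{(\omega)}$, and it can do no better, since the theory itself may have that degree \cite{an}. For trivial strongly minimal theories, Goncharov, Harizanov, Laskowski, Lempp and McCoy \cite{ghllm} obtained the bound $0''$, which is optimal by work of Khoussainov, Laskowski, Lempp and Solomon \cite{klls}. Andrews and Knight \cite{ak} then proved the bound $0'''$ for all strongly minimal theories. For uncountably categorical theories in general, to our knowledge neither an arithmetical upper bound nor a lower bound beyond $0''$ was known.

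We shall settle both points. If an uncountably categorical theory has an arithmetical model, then for some $n$ all its countable models have $0^{(n)}$-computable copies (Corollary \ref{categorical}). The same holds for the theory of any group of finite Morley rank (Corollary \ref{groups}). On the other hand, for every $n$ there is an uncountably categorical theory whose prime model is computable, while every copy of any other countable model computes $0^{(n)}$ (Theorem \ref{lower}). So {\em arithmetical} is the exact answer.

The upper bound rests on an analogue of a theorem of Palac\'\i n and Wagner \cite{pw}. They show that non-$n$-ampleness is preserved under analysability by treating internal types first, and then reducing an analysable type to its first level, a notion going back to Buechler \cite{bu}. We prove preservation, by induction on their levels, for a property of definable sets which we call {\em presentability}, and which for strongly minimal sets is the content of the Andrews--Knight theorem. The main work lies in the internal step. A model need not be algebraic over a strongly minimal set, and to rebuild it one has to choose coordinates in infinitely many fibres which constrain each other. We make these choices greedily, using only four quantifiers, and show afterwards that they can all be realized at once, because the constraints are cosets in binding groups. The use of such groups in a tower over a strongly minimal set is due to Zilber \cite{zi}; see also Hrushovski \cite{hr} for internal covers.

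For stability theory we follow \cite{pi}. Languages are computable, and functions are replaced by their graphs. Except in Section \ref{sec-lower}, $T$ is a complete $\omega$-stable theory with monster model $\M$, and elements and definable sets are taken in $\M^{eq}$. In particular a finite tuple is an element, and a finite disjoint union of $\emptyset$-definable sets is $\emptyset$-definable.

\section{Internality, levels and covers}
Fix an infinite $\emptyset$-definable set $D$. A stationary type $\tp(a/A)$ is {\em $D$-internal} if $a\in\dcl(B\cup D)$ for some $B\supseteq A$ independent of $a$ over $A$. It is {\em almost $D$-internal} if this holds with $\acl$ in place of $\dcl$. An element $a$ is {\em $D$-analysable} if there is a sequence $(a_i:i<\alpha)$ in $\dcl(a)$, with $a$ algebraic over it, such that the strong type of each $a_i$ over its predecessors is $D$-internal.

\begin{definition}[{\cite[Definition 3.1]{pw}}] The {\em levels} of $a$ are $\ell_0(a)=\acl(\emptyset)$ and, for $\alpha>0$,
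$$\ell_\alpha(a)=\Big\{b\in\acl(a):\tp\Big(b\Big/\bigcup_{\beta<\alpha}\ell_\beta(a)\Big)\text{ is almost $D$-internal}\Big\}.$$
\end{definition}
The levels form an increasing chain of algebraically closed sets, and each is the first level of $a$ over the union of the earlier ones.

\begin{fact}[{\cite[Remark 3.2 and Lemma 2.7]{pw}}]\label{levels}\mbox{}
\begin{enumerate}
\item An element $a$ is $D$-analysable if and only if $a\in\ell_\alpha(a)$ for some $\alpha$.
\item If $A=\acl(A)$ and $\tp(b/A)$ is almost $D$-internal, then $b$ is interalgebraic over $A$ with some $b'$ such that $\tp(b'/A)$ is $D$-internal.
\end{enumerate}\end{fact}

\begin{definition} A type $\tp(a/e)$ is {\em $D$-generated} if there is a finite tuple $b$ of its realizations such that every realization lies in $\dcl(eb\cup D)$.\end{definition}
The next lemma is the well-known existence of fundamental systems of solutions; see \cite[Section 7.4]{pi}.

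\begin{lemma}\label{generated} Algebraic types and stationary $D$-internal types over an element $e$ are $D$-generated.\end{lemma}
\bew For an algebraic type, let $b$ list all realizations. Suppose $p=\tp(a/e)$ is stationary and $D$-internal. Choose $B=\acl(B)\ni e$ independent of $a$ over $e$, and a tuple $c$ from $D$, with $a\in\dcl(Bc)$. Then $a$ is definable over $c$ and the canonical base of $\tp(ac/B)$. This canonical base is definable over a finite Morley sequence $(a_ic_i:i<k)$ in $\tp(ac/B)$, which we take independent of $ac$ over $B$. Put $b^0=(a_i:i<k)$. Then $a\in\dcl(b^0\cup D)$, and $a$ is independent of $b^0$ over $e$. By stationarity, every realization of $p$ independent of $b^0$ over $e$ lies in $\dcl(eb^0\cup D)$. Let $w<\omega$ be the weight of $p$, and let $b$ consist of $w+1$ independent conjugates of $b^0$ over $e$. Every realization of $p$ is independent of one of them.\qed

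We shall use the following device without further comment. Finitely many definable partial functions on powers of an infinite set can be merged into one, by adding variables whose pattern of equalities selects the function.

\begin{definition} A {\em cover} of a $\emptyset$-definable set $P$ is a $\emptyset$-definable set $Q$, together with a $\emptyset$-definable map $\pi:Q\to P$ and a $\emptyset$-definable partial map $F:Q\times P^n\to Q$, such that for every $q\in Q$ the image of $F(q,\cdot)$ is exactly the fibre $\pi^{-1}(\pi(q))$.\end{definition}
Thus each point of $Q$ provides coordinates from $P$ for its own fibre.

\begin{lemma}\label{tocover} Let $E$ be $\emptyset$-definable, $e\in E$, and $\tp(a/e)$ be $D$-generated. Then there are $\emptyset$-definable sets $Q$ and $X$, with $a\in X\subseteq\dcl(Q\cup D)$, such that $Q$ is a cover of $P\sqcup D\sqcup E$ for every $\emptyset$-definable $P$.\end{lemma}
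\bew Let $b=(b_1,\ldots,b_k)$ witness that $\tp(a/e)$ is $D$-generated. By compactness there are a $\emptyset$-definable partial function $f$ and a formula in $\tp(a/e)$, defining a set $X_e$, such that $X_e\subseteq f(e,b,D^m)$. Put
$$Q=\{(e',b'):e'\in E,\ b'\in X_{e'}^k,\ X_{e'}\subseteq f(e',b',D^m)\}$$
and $\pi(e',b')=e'$. For $z_1,\ldots,z_k\in D^m$ put
$$F((e',b'),z_1,\ldots,z_k)=(e',f(e',b',z_1),\ldots,f(e',b',z_k))$$
whenever the right-hand side is defined and lies in $Q$. This is a cover, and $(e,b)\in Q$. Take for $X$ the union of the sets $X_{e'}$ with $e'\in\pi(Q)$.\qed

\section{Sections of a cover}
In this section $\A$ is a countable $\omega$-stable structure with universe $P\sqcup Q$, where $(Q,\pi,F)$ is a cover of $P$. We assume that equality, $P$, $Q$ and the graphs of $\pi$ and $F$ are among the basic relations of $\A$. There may be infinitely many others. The classes $\Sigma_k$ and $\Pi_k$ of formulas refer to this language.

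We need two standard lemmas. The first is Shelah's proof of definability of types \cite[Section II.2]{sh}, with the quantifiers counted.

\begin{lemma}\label{definable} Let $\theta(y;x)$ be existential and $q$ a tuple in $\A$. Then the set
$$\theta(q;P)=\{p\in P^{|x|}:\A\models\theta(q;p)\}$$
is defined by a $\Sigma_2$ formula with parameters in $P$.\end{lemma}
\bew Write $R(\varphi)\ge r$ if there are tuples $p_\eta$ in $P$ for $\eta\in2^{<r}$, and realizations $q_\nu$ of $\varphi(y)$ for $\nu\in2^r$, such that $\theta(q_\nu;p_{\nu\res i})$ holds exactly when $\nu(i)=1$, for all $i<r$. By stability this rank is finite. Consider the finite conjunctions of formulas $\theta(y;p)$ and $\neg\theta(y;p)$, with $p$ in $P$, which are true of $q$. Choose one, $\varphi$, of minimal rank $r$.

If $\theta(q;p)$ holds, then $R(\varphi\wedge\theta(y;p))\ge r$ by minimality. If it fails, then $R(\varphi\wedge\neg\theta(y;p))\ge r$, so $R(\varphi\wedge\theta(y;p))<r$, as otherwise $R(\varphi)>r$. Thus $\theta(q;P)$ is defined by the condition $R(\varphi\wedge\theta(y;x))\ge r$. This consists of existential quantifiers followed by a Boolean combination of existential formulas.\qed

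The second is the usual argument that a projective system of torsors for algebraic groups has a non-empty limit.

\begin{lemma}\label{cosets} Let $(H_u:u\in U)$ be a countable family of groups definable in $\A^{eq}$. Let $\mathcal C$ be a family of subsets of $\prod_uH_u$, each of which is the preimage of a right coset of a definable subgroup of a finite subproduct. If $\mathcal C$ has the finite intersection property, then $\bigcap\mathcal C\ne\emptyset$.\end{lemma}
\bew Enumerate $U$ as $u_0,u_1,\ldots$. Finite intersections of members of $\mathcal C$ are again of the given form, so their projections to $H_{u_0}$ are a downward directed family of cosets of definable subgroups. By the descending chain condition in $\omega$-stable groups, this family has a smallest member. Pick $h_0$ in it. Adding the set $\{\sigma:\sigma_{u_0}=h_0\}$ to $\mathcal C$ preserves the hypotheses, so we can continue with $u_1$, and so on. Every $C\in\mathcal C$ depends on finitely many coordinates, and contains a point which agrees with $(h_0,h_1,\ldots)$ on them. Hence $(h_0,h_1,\ldots)\in C$.\qed

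\begin{theorem}\label{lifting} Let $Y\subseteq\omega$. Suppose that $P$ is a $Y$-computable subset of $\omega$, and that truth in $\A$ of $\Sigma_4$ sentences with parameters in $P$ is $Y$-decidable. Then $\A$ has a $Y$-computable copy.\end{theorem}
\bew We may assume $Q\ne\emptyset$. The set $U=\pi(Q)$ is $Y$-computable. For $u\in U$ put $Q_u=\pi^{-1}(u)$, and introduce a variable $y_u$. A {\em section} is an element $q=(q_u:u\in U)$ of $\prod_uQ_u$.

A {\em pattern} is a formula $\theta(y;x)$ of one of two kinds. Those of the first kind are the formulas $R(t_1,\ldots,t_k)$, where $R$ is a basic relation and each $t_j$ is either a single variable $x_j$, or a term $F(y_u,x_j)$ with $u\in U$ and $x_j$ an $n$-tuple of variables. Here all the $x$-variables are distinct and range over $P$, and the formula includes the assertion that its terms are defined. Those of the second kind are the formulas $F(y_u,x)=y_u$. Patterns are existential, and each involves finitely many $y_u$. List them $Y$-computably as $(\theta_s:s<\omega)$.

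We choose $\Sigma_2$ formulas $\delta_s(x)$ with parameters in $P$ so that, for every $s$, some section $q$ satisfies
\begin{equation}\label{cond}\theta_t(q;P)=\delta_t(P)\quad\text{for all }t\le s.\end{equation}
Suppose $\delta_0,\ldots,\delta_{s-1}$ are chosen, with witness $q$. Lemma \ref{definable}, applied to $\theta_s$ and $q$, shows that a suitable $\delta_s$ exists. Condition (\ref{cond}) is $\Pi_3$ in finitely many of the $q_u$, so the existence of a witness is a $\Sigma_4$ statement with parameters in $P$. We can therefore find $\delta_s$ by a $Y$-computable search. The witness may change from one stage to the next.

\begin{claim} A single section $q$ satisfies $\theta_s(q;P)=\delta_s(P)$ for all $s$.\end{claim}
\bewbeh For $u\in U$, let $H_u$ be the group of permutations $\sigma$ of $Q_u$ such that
$$\sigma(F(z,p))=F(\sigma(z),p)\quad\text{for all $z\in Q_u$ and $p\in P^n$},$$
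one side being defined exactly when the other is. Since $F(z,\cdot)$ is onto $Q_u$, such a permutation is determined by its value at any one point. Consider the three patterns
$$F(y_u,x)=F(y_u,x'),\qquad F(y_u,x)=y_u,\qquad F(F(y_u,x),x')=F(y_u,x'').$$
Two points of $Q_u$ in the same $H_u$-orbit give these patterns the same solution sets. Conversely, suppose that $z$ and $z'$ give them the same solution sets. By the first pattern, $F(z,p)\mapsto F(z',p)$ is a well-defined permutation of $Q_u$. By the second it sends $z$ to $z'$, and by the third it belongs to $H_u$. It follows that the orbits are definable. After choosing a point of $Q_u$ we may identify $H_u$ with its orbit, and then the group law and the action on $Q_u$ are definable.

Let $O_u$ be the set of points of $Q_u$ which give these three patterns the solution sets prescribed by the corresponding formulas $\delta_s$. By (\ref{cond}) it is non-empty, so it is an orbit. Hence $H=\prod_uH_u$ acts regularly on $O=\prod_uO_u$. Put
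$$C_s=\{q\in O:\theta_s(q;P)=\delta_s(P)\}.$$
These sets have the finite intersection property. Indeed, given finitely many of them, apply (\ref{cond}) at a stage which includes their patterns, as well as the three patterns above for each of the finitely many $u$ involved. Then replace the remaining coordinates of the witness by arbitrary points of the respective orbits $O_u$.

If $\theta_s$ is of the second kind, then $C_s=O$. Otherwise $\theta_s$ is $R(t_1,\ldots,t_k)$. Put $X_j=P$ if $t_j$ is a variable, and $X_j=Q_u$ if $t_j$ involves $y_u$. Let $H$ act trivially on $P$, and let $K_s\le H$ be the stabilizer of the set $R\cap(X_1\times\cdots\times X_k)$. This is the preimage of a definable subgroup of a finite subproduct. Now for $q\in C_s$ and $\sigma\in H$ we have $t_j(\sigma q,x)=\sigma t_j(q,x)$, and as $x$ varies, the tuple $(t_j(q,x):j\le k)$ runs through all of $X_1\times\cdots\times X_k$. So $\sigma q\in C_s$ if and only if $\sigma\in K_s$.

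Fix $o\in O$ and identify $\sigma\in H$ with $\sigma o$. Then $C_s$ becomes a right coset of $K_s$, and $\bigcap_sC_s\ne\emptyset$ by Lemma \ref{cosets}.\qed

Take $q$ as in the Claim. Let every $p\in P$ name itself, and let a pair $(u,p)\in U\times P^n$ name $F(q_u,p)$ whenever this is defined. Every element of $\A$ has a name. The Claim shows that each of the following is expressed by some $\delta_s$, which we can find $Y$-computably: that a pair is a name, that two names denote the same element, and that a tuple of names denotes a tuple in a given basic relation. So all these questions are $Y$-decidable. Keeping the least name of each element yields a $Y$-computable copy of $\A$.\qed

\begin{remark} We do not compute the section $q$, only the description of $\A$ in its coordinates. Note also that $\A$ is not assumed saturated. The chain condition is what allows us to realize infinitely many conditions inside $\A$ itself.\end{remark}

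\section{Presentability and strong presentability}
Suppose now that $T$ has an arithmetical model, and fix one such model $M$. We code imaginaries of $M$ by their least representatives, so that each definable set or relation of $M^{eq}$, taken on its own, is arithmetical.

\begin{definition} Let $P$ be $\emptyset$-definable. A sequence $(R_i:i<\omega)$ of $\emptyset$-definable relations on $P$ is {\em arithmetical} if the arity of $R_i$ is a computable function of $i$, and the sets $R_i(M)$ are uniformly computable in some $0^{(m)}$.

The set $P$ is {\em presentable} if for every such sequence there is $n<\omega$ such that, for every countable $N\models T$, the structure
$$(P(N);R_i(N):i<\omega)$$
has a $0^{(n)}$-computable copy.\end{definition}
We have to allow all arithmetical sequences, since the structure we need on $P$ will depend on what lies above it.

\begin{lemma}\label{dcl} If $P$ is infinite and presentable, then so is every infinite $\emptyset$-definable set $P'\subseteq\dcl(P)$.\end{lemma}
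\bew By compactness there is a $\emptyset$-definable surjection $f:X\to P'$ with $X\subseteq P^k$. Let $(R_i)$ be an arithmetical sequence on $P'$. The set $X$, the relation $f(x)=f(x')$ and the preimages of the $R_i$ form an arithmetical sequence on $P$. From a copy of the resulting structure on $P(N)$ we compute a copy of $(P'(N);R_i(N):i<\omega)$, by choosing least representatives for the fibres of $f$.\qed

\begin{proposition}\label{cover} If $P$ is presentable and $Q$ is a cover of $P$, then $P\sqcup Q$ is presentable.\end{proposition}
\bew Let $(R_i)$ be an arithmetical sequence on $P\sqcup Q$. We may assume that it includes equality, $P$, $Q$ and the graphs of $\pi$ and $F$. For $N\models T$ let $\A(N)$ be the corresponding structure. It is interpretable in $N$, and hence $\omega$-stable.

The relations on $P$ defined by the $\Sigma_4$ formulas in the language of $\A(N)$ are $\emptyset$-definable in $T$. On $M$ they are uniformly computable in the fourth jump of $\A(M)$, so they form an arithmetical sequence. As $P$ is presentable, there is $n$ such that for every countable $N$ we can identify $P(N)$ with a subset of $\omega$ so that the hypothesis of Theorem \ref{lifting} holds with $Y=0^{(n)}$. Thus $\A(N)$ has a $0^{(n)}$-computable copy.\qed

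It is not clear from the definition that a union of two presentable sets is presentable. We therefore use a relative notion, where $D$ is again a fixed infinite $\emptyset$-definable set.

\begin{definition} A $\emptyset$-definable set $X$ is {\em strongly presentable} (over $D$) if $P\sqcup X$ is presentable for every presentable $P$ with $D\subseteq\dcl(P)$. We write $W$ for the union of all strongly presentable sets.\end{definition}
By Lemma \ref{dcl}, finite sets of $\emptyset$-definable elements are strongly presentable, and so is the product of two strongly presentable sets. Hence $W$ contains $\dcl(\emptyset)$ and is closed under forming finite tuples.

\begin{lemma}\label{step} If $e\in W$ and $\tp(a/e)$ is $D$-generated, then $a\in W$. In particular $W$ is algebraically closed.\end{lemma}
\bew Let $E\ni e$ be strongly presentable, and take $Q$ and $X\ni a$ from Lemma \ref{tocover}. Suppose $P$ is presentable and $D\subseteq\dcl(P)$. Then $P\sqcup E$ is presentable. So is $P\sqcup D\sqcup E$ by Lemma \ref{dcl}, and so is $P\sqcup D\sqcup E\sqcup Q$ by Proposition \ref{cover}. The definable closure of the last set contains $P\sqcup X$, which is therefore presentable. Thus $X$ is strongly presentable. The second assertion follows from Lemma \ref{generated}.\qed

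\begin{corollary}\label{firstlevel} If $A=\acl(A)\subseteq W$ and $\tp(b/A)$ is almost $D$-internal, then $b\in W$.\end{corollary}
\bew Take $b'$ as in Fact \ref{levels}(2). By $\omega$-stability there is $e\in A$ such that $\tp(b'/e)$ is stationary, $b'$ is independent of $A$ over $e$, and $b\in\acl(eb')$. Then $\tp(b'/e)$ is $D$-internal. Lemmas \ref{generated} and \ref{step} give $b'\in W$, and then $b\in W$.\qed

\begin{theorem}\label{analysable} Let $X$ be an infinite $\emptyset$-definable set all of whose elements are $D$-analysable. If $D$ is presentable, then so is $X$.\end{theorem}
\bew Let $a\in X$. We have $\ell_0(a)\subseteq W$ by Lemma \ref{step}, and hence $\ell_\alpha(a)\subseteq W$ for all $\alpha$, by induction and Corollary \ref{firstlevel}. So $a\in W$ by Fact \ref{levels}(1). By compactness, $X$ is contained in a finite union of strongly presentable sets $X_1,\ldots,X_k$. Adding these to $D$ one at a time, we see that $D\sqcup X_1\sqcup\cdots\sqcup X_k$ is presentable. Now apply Lemma \ref{dcl}.\qed

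\section{Arithmeticity of countable models}
It remains to provide a presentable set to start from. We use the theorem of Andrews and Knight in its relativized form.

\begin{fact}[\cite{ak}]\label{AK} If a strongly minimal theory has a $Y$-computable model, then each of its countable models has a $Y'''$-computable copy.\end{fact}

\begin{lemma}\label{base} Suppose $T$ has an arithmetical model $M$, and $D_1,\ldots,D_r$ are pairwise orthogonal $\emptyset$-definable strongly minimal sets. Then $D_1\sqcup\cdots\sqcup D_r$ is presentable.\end{lemma}
\bew For $r=1$ this is Fact \ref{AK}, because any family of definable relations makes $D_1$ a strongly minimal structure.

In general, let $(R_i)$ be an arithmetical sequence. By splitting each relation according to the summands in which its arguments lie, we may assume that $R_i\subseteq D_1^{n_1}\times\cdots\times D_r^{n_r}$, where the exponents depend on $i$ and factors with exponent $0$ are ignored. Let $E_{i,j}$ be the equivalence relation on $D_j^{n_j}$ of having the same fibre in $R_i$. By orthogonality, a tuple from $D_j$ is independent of the union of the other summands, so its fibre is determined by its strong type. Hence $E_{i,j}$ has boundedly many classes, and so finitely many. Clearly $R_i$ is a union of products of such classes.

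Let $C_{i,j,l}$ be the $l$-th class of $E_{i,j}$, ordered by least representatives in $M$, and let it be empty if there are too few classes. A fixed finite number of jumps computes the sets $C_{i,j,l}(M)$ uniformly, and also the table which lists, for each $i$, the products making up $R_i$.

Let $N\models T$ be countable, and view $M$ and $N$ as elementary submodels of $\M$. The sets $C_{i,j,l}$ are definable over $\acl(\emptyset)$, so for each $j$ they induce elementarily equivalent strongly minimal structures on $D_j(M)$ and $D_j(N)$. By Fact \ref{AK} the structure on $D_j(N)$ has a $0^{(n)}$-computable copy, with $n$ independent of $N$. Take the disjoint union of these $r$ copies, and recover the relations $R_i$ from the table.\qed

\begin{theorem}\label{main} Let $T$ be $\omega$-stable. Suppose there are finitely many strongly minimal sets, definable over the prime model, such that over their parameters every element is analysable in their union. If $T$ has an arithmetical model, then there is $n<\omega$ such that every countable model of $T$ has a $0^{(n)}$-computable copy.\end{theorem}
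\bew The parameters form a finite tuple whose type is isolated, and hence realized in every model. So we may name them. If two of the strongly minimal sets are non-orthogonal, each is almost internal to the other, and we can discard one. Thus we may assume that they are pairwise orthogonal. Their disjoint union is presentable by Lemma \ref{base}, so the home sort is presentable by Theorem \ref{analysable}. The basic relations of the language form an arithmetical sequence on it, and the result follows.\qed

\begin{corollary}\label{categorical} If an uncountably categorical theory has an arithmetical model, then there is $n<\omega$ such that all its countable models have $0^{(n)}$-computable copies.\end{corollary}
\bew Such a theory is $\omega$-stable and has a strongly minimal set $D$ definable over its prime model \cite{bl}. Every non-algebraic type is non-orthogonal to $D$, so every element is $D$-analysable; see \cite{zi} or \cite[Section 7.4]{pi}.\qed

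\begin{corollary}\label{groups} Let $G$ be an arithmetical group of finite Morley rank, possibly with additional structure. Then there is $n<\omega$ such that every countable model of $\Th(G)$ has a $0^{(n)}$-computable copy.\end{corollary}
\bew We may assume that $G$ is infinite. The hypothesis of Theorem \ref{main} holds by Lascar's analysis \cite{la}, which we recall in order to keep track of parameters; see \cite[Chapter 2]{po} for the facts used. Work over the prime model. Put $G_0=1$, and suppose $G_j$ is a definable normal subgroup of infinite index. Since $\Th(G)^{eq}$ eliminates $\exists^\infty$, the quotient $G/G_j$ has a strongly minimal subset $D_j$ definable over the prime model. After removing finitely many points and translating, we may assume that $D_j$ is indecomposable and contains $1$. By Zilber's indecomposability theorem, its conjugates generate a definable normal subgroup $G_{j+1}/G_j$ in finitely many steps. This subgroup is infinite, definable over the prime model, and $D_j$-internal. As the rank is finite, some $G_r$ has finite index. For any $g$, the cosets $gG_r,\ldots,gG_0$ now form an analysis of $g$ in $D_0\sqcup\cdots\sqcup D_{r-1}$.\qed

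\section{Failure of a uniform bound}\label{sec-lower}
In Fact \ref{AK} the number of jumps does not depend on the theory. We now show that in Corollary \ref{categorical} it must. The idea is to code $0^{(n)}$ into a quantifier-free type of high Morley rank, and to hide the coordinates which make the theory categorical.

A {\em tree} is a non-empty subset $\S$ of $\omega^{<\omega}$ closed under initial segments. For $\sigma\in\S$ let $\S_\sigma$ be the set of its extensions in $\S$, including $\sigma$. The coding by settling times in the next lemma is in the spirit of the constructions of countable $\Pi^0_1$ classes in \cite{ccssw}.

\begin{lemma}\label{tree} For every $n$ there are a computable tree $\S$, an infinite branch $f$ of $\S$ computing $0^{(n)}$, and an arithmetical bijection $\iota:\S\to\omega^{n+1}$, such that
\begin{enumerate}
\item every $\iota(\S_\sigma)$ is definable with parameters in the pure set $(\omega,=)$;
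\item $\iota(\S_{f\res k})=\{(x_0,\ldots,x_n):x_0\ge k\}$ for all $k<\omega$.
\end{enumerate}\end{lemma}
\bew By induction on $j\le n$ we find such data with $\S$ computable in $0^{(n-j)}$ and $\iota:\S\to\omega^{j+1}$. For $j=0$, let $f$ be the characteristic function of $0^{(n)}$, let $\S$ be the set of its finite initial segments, and let $\iota$ be the length.

Suppose $\S,f,\iota$ are given, with $\S$ computable in $Y'$, where $Y=0^{(n-j-1)}$. By the limit lemma there is a $Y$-computable approximation $\chi_t(\sigma)$ to the characteristic function of $\S$. For $\sigma\in\S$, let $m(\sigma)$ be the least $m$ such that $\chi_t(\sigma)=1$ for all $t\ge m$.

Consider finite sequences of pairs $\tau=((a_i,m_i):i<l)$, and put $\sigma_i=(a_0,\ldots,a_i)$. The {\em size} of $\tau$ is $\|\tau\|=l+\sum_i(a_i+m_i)$; there are finitely many sequences of each size. Call $\tau$ {\em correct} if $\sigma_i\in\S$ and $m_i=m(\sigma_i)$ for all $i<l$. Each $\sigma\in\S$ is thus the sequence of first coordinates of a unique correct sequence $\sigma^*$. Call $\tau$ {\em $s$-plausible} if for all $i<l$
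\begin{itemize}
\item $\chi_t(\sigma_i)=1$ whenever $m_i\le t\le s$, and
\item $m_i=0$ or $\chi_{m_i-1}(\sigma_i)=0$.
\end{itemize}
This is $Y$-decidable, it becomes stronger as $s$ grows, and it holds for all $s$ precisely when $\tau$ is correct.

Let $\S^*$ be the set of all $\tau$ whose proper initial segments are all $\|\tau\|$-plausible. After coding pairs by numbers, this is a $Y$-computable tree. It contains every correct sequence, together with all its one-step extensions. An incorrect $\tau\in\S^*$ fails to be $s$-plausible for some $s$. Its proper extensions in $\S^*$ then have size less than $s$, so $\S^*_\tau$ is finite.

For $\tau\in\S^*$ put $\rho(\tau)=\sigma$, where $\sigma^*$ is the longest correct initial segment of $\tau$. Every fibre of $\rho$ is infinite, as $\sigma^*$ has infinitely many incorrect one-step extensions. Put $\iota^*(\tau)=(\iota(\rho(\tau)),k)$ if $\tau$ is the $k$-th element of its fibre. This is an arithmetical bijection onto $\omega^{j+2}$, and
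$$\iota^*(\S^*_{\sigma^*})=\iota(\S_\sigma)\times\omega\qquad\text{for all }\sigma\in\S.$$
All other sets $\S^*_\tau$ are finite, so (1) is preserved. The branch $f^*=\bigcup_k(f\res k)^*$ computes $f$ and satisfies (2).\qed

The coordinates are hidden by a version of Marker's extensions \cite{ma}, as used by Goncharov and Khoussainov \cite{gk}.

\begin{lemma}\label{marker} Let $\A$ be a structure with infinite computable universe $A$, and let $R\subseteq A^k$ be a basic relation computable in $Y'$. Then one can add two computable sets $V$ and $Z$ to the universe, together with predicates for $A,V,Z$ and two $Y$-computable relations, so that
\begin{enumerate}
\item $R$ is $\emptyset$-definable from the new relations;
\item $V$ and $Z$ are in $\emptyset$-definable bijection with $\emptyset$-definable sets of $\A^{eq}$, and these bijections carry the new relations to $\emptyset$-definable relations of $\A^{eq}$.
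\end{enumerate}\end{lemma}
\bew Let $\chi_t$ be a $Y$-computable approximation to $R$. Let $V$ be a copy of the set $A^k\times\omega$, with no structure on it. Call $(v,m)\in V$ {\em good} if $m$ is least such that $\chi_t(v)=1$ for all $t\ge m$. Then
$$H=\{((v,m),v):(v,m)\text{ is good}\}\subseteq V\times A^k$$
is the graph of a bijection from the good pairs onto $R$. The set of pairs which are not good, and the complement of $H$ in $V\times A^k$, are infinite and computably enumerable in $Y$. Choose a $Y$-computable bijection $\beta$ from $A$ onto the former, and a $Y$-computable bijection $\gamma$ from a copy $Z$ of $\omega$ onto the latter. The new relations are the graphs of $\beta$ and $\gamma$.

Now $H$ is definable from $\gamma$, and $R$ is a projection of $H$. Moreover $H$ and $\beta$ identify $V$ with $R\sqcup A$, and $\gamma$ identifies $Z$ with the complement of $H$. This gives (2).\qed

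\begin{theorem}\label{lower} For every $n<\omega$ there is an almost strongly minimal theory whose prime model is computable, and such that every copy of any other countable model computes $0^{(n)}$.\end{theorem}
\bew Take $\S$, $f$ and $\iota$ from Lemma \ref{tree}, and let $D$ be a copy of $\omega$. Let $\A$ be the structure on $\S\sqcup D$ with a predicate for $D$, the graph $\Gamma$ of $\iota:\S\to D^{n+1}$, and unary predicates $P_\sigma=\S_\sigma$ for $\sigma\in\omega^{<\omega}$, where $P_\sigma$ is empty if $\sigma\notin\S$. The $P_\sigma$ are uniformly computable, and $\Gamma$ is arithmetical.

By Lemma \ref{tree}(1), the $P_\sigma$ are definable with parameters from $\Gamma$. So $D$ is strongly minimal, and every model is contained in the definable closure of $D$. By Lemma \ref{tree}(2), each $k\in D$ is $\emptyset$-definable, being the initial coordinate of the elements of $P_{f\res k}\setminus P_{f\res(k+1)}$. Hence $\A$ is the prime model, and any other model has a new element $d\in D$. The element $a$ with coordinates $(d,\ldots,d)$ lies in $P_{f\res k}$ for every $k$. Since the predicates $P_\sigma$ with $\sigma$ of length $k$ are pairwise disjoint, the atomic type of $a$ computes $f$, and therefore $0^{(n)}$.

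Finally, suppose $\Gamma$ is computable in $0^{(m)}$ with $m>0$. Apply Lemma \ref{marker} and delete $\Gamma$ from the language. This replaces $\Gamma$ by two relations computable in $0^{(m-1)}$. Treat these in the same way; after finitely many steps we reach a computable structure $\B$. By Lemma \ref{marker}, the models of $\Th(\B)$ are just the models of $\Th(\A)$ with finitely many imaginary sets added. So $\Th(\B)$ is almost strongly minimal, with prime model $\B$. The $P_\sigma$ are still basic relations, so any other model still has an element whose atomic type computes $0^{(n)}$.\qed

Almost strongly minimal theories are uncountably categorical. Hence no $n$ works for all theories in Corollary \ref{categorical}.

\section{Final Remarks}
For ampleness, domination allows one to replace an element by its first level once and for all \cite[Theorem 3.6]{pw}. For presentability we climb through all the levels, and pay four jumps for each cover, in addition to the complexity of the finitely many formulas which describe the analysis. We do not know whether the cost of the covers is unavoidable. The examples of Theorem \ref{lower} say nothing about it, since they have a single level. Their Morley rank, however, grows with $n$.

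\begin{question} For an uncountably categorical theory with a computable model, can the number of jumps in Corollary \ref{categorical} be bounded in terms of the Morley rank alone?\end{question}

The proof of Theorem \ref{lower} also relies on infinitely many unary predicates. It would be interesting to know whether there is a uniform bound for theories in finite languages.

\end{document}
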